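\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}^2}
\def\ze{\zeta}
\def\la{\lambda}
\def\om{\omega}
\def\ep{\varepsilon}
\def\pd{\partial}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cB{\mathcal{B}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Convergence of the low-frequency expansion and divergence\\ of the late-time expansion for waves on Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the nature of the two expansions behind Price's law for scalar waves on a subextremal Kerr black hole. The low-frequency expansion converges: the cut-off resolvent, with all angular modes included, is a holomorphic function of $\ze$ and $\ze^2\log\ze$, where $\ze$ is the Laplace variable. The late-time expansion diverges whenever Price's constant is nonzero. We compute its leading logarithms to all orders and the exact growth of its terms, which is of type $n!(\log n)^{n/2}$. When truncated at an order proportional to time, the series gives the solution up to an exponentially small error.
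\end{abstract}

\section{Introduction}

This paper answers two questions about the scalar wave equation on a Kerr black hole of mass $M$ and specific angular momentum $a$, $|a|<M$. Does the expansion of the resolvent at zero frequency converge? And does the resulting expansion of a wave in powers of $1/t$ and $\log t$ converge or, if it does not, how accurately does it describe the wave? We first review what is known about these expansions.

In 1972 R.H.~Price~\cite{Price} predicted that a wave with compactly supported data outside a black hole decays like $t^{-3}$. E.W.~Leaver~\cite{Leaver} traced this tail to a branch point of the Green function at zero frequency. The upper bound was proved by R.~Donninger, W.~Schlag and A.~Soffer~\cite{DSS} for $a=0$, and by D.~Tataru~\cite{Tataru} for a class of stationary spacetimes. On Kerr, the leading term was obtained by P.~Hintz~\cite{Hintz}, who showed that the first singular term of the resolvent is a multiple of $\ze^2\log\ze$, and by Y.~Angelopoulos, S.~Aretakis and D.~Gajic~\cite{AAG}. Resolvent arguments of this kind can be iterated to any order, as in the work of S.-Z.~Looi and E.~Sussman~\cite{LS} on the Schr\"odinger equation, but they do not control how the constants depend on the order. T.~Stucker~\cite{Stucker} continued the Kerr resolvent meromorphically to a sector of finite opening, found a pole-free strip at high frequency, and excluded the accumulation of poles at the origin (see also D.~Gajic and C.~Warnick~\cite{GW}).

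In the physics literature the expansions are computed one angular mode at a time, by the method of S.~Mano, H.~Suzuki and E.~Takasugi~\cite{MST}. High-order tails, including logarithms, were found in this way by M.~Casals, C.~Kavanagh, J.~Neef and A.~Ottewill~\cite{CO,CKO,CKNO}. The logarithms come from a frequency-dependent exponent, the renormalized angular momentum. It is a monodromy exponent of the radial equation at infinity (see~\cite{CLMR} for the monodromy approach), and it has been used to resum logarithms in gravitational waveforms~\cite{ILPZ}. These ideas underlie our proof. What they do not supply is a domain of convergence common to all modes, with bounds that allow the modes to be summed.

Convergent expansions with logarithms are known for compactly supported perturbations of exactly conic or Euclidean ends, by work of J.~M\"uller and A.~Strohmaier~\cite{MS} and of T.J.~Christiansen and K.~Datchev~\cite{CD}. O.~Costin and M.~Huang~\cite{CH} proved the Borel summability of late-time expansions for a class of one-dimensional Schr\"odinger equations. None of these results applies to the long-range metric of a black hole and, to our knowledge, both questions above were open even for $a=0$.

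Section~\ref{s.prel} fixes the notation, recalls the known properties of the resolvent away from zero frequency, and separates variables. Section~\ref{s.mono} studies the radial equation. The main observation is that, for angular momentum $\ell$, its monodromy is uniformly close to the identity when it is read on a circle of radius comparable to $\sqrt{\ell+1}$ (Subsection~\ref{ss.rays}). The maximum principle then turns orders of vanishing, computed for each mode separately in Subsection~\ref{ss.zero}, into estimates valid for all modes at once (Subsection~\ref{ss.two}). In Section~\ref{s.conv} we join this with an energy estimate that reaches the horizon and obtain Theorem~\ref{th.conv}: near the origin the resolvent equals $\cR(\ze,\ze^2\log\ze)$, where $\cR$ is a holomorphic operator-valued function of two variables.

Section~\ref{s.time} treats a wave $\psi$ with smooth, compactly supported source, on a bounded range of the radius. Theorem~\ref{th.exp} gives an expansion
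\[
\psi\sim\sum_{n\ge3}t^{-n}T_n(\log t),\qquad \deg T_n\le (n-3)/2,
\]
with remainder estimates that are uniform in the order. They yield an exponentially accurate form of Price's law (Corollary~\ref{cor.least}). The highest logarithm of every odd order is computed in Proposition~\ref{pro.top}. From it we deduce in Theorem~\ref{th.div} that, if $T_3\ne0$, then at each point of space
\[
\limsup_{n\to\infty}\left(\frac{|t^{-n}T_n(\log t)|}{n!\,(\log n)^{n/2}}\right)^{1/n}
=\frac Mt\sqrt{\frac{28}{3\log(9/2)}}\qquad\text{for almost every }t>0 .
\]
So the series diverges, slightly faster than a Gevrey series of order one, at a rate that does not depend on the rotation of the black hole.

Our results concern scalar waves in bounded spatial regions. We prove that the Borel transform of the late-time series converges, and that its incomplete Laplace transform recovers the wave up to an exponentially small error. We do not claim that the Borel transform has exponential growth along a whole ray, which would require control of the resolvent far from the origin on its branch cut.

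\section{Preliminaries}\label{s.prel}

We fix $M>0$ and $|a|<M$, and put
\[
b=\sqrt{M^2-a^2}>0,\qquad x=r-M,\qquad \Delta=r^2-2Mr+a^2=x^2-b^2 .
\]
The event horizon is $x=b$. For large $r$, $r_*$ denotes a primitive of $(r^2+a^2)/\Delta$. The Laplacian and the area element of the unit sphere are $\Delta_{\Sp}$ and $dS$. The orthonormal spherical harmonics are $e_{\ell m}$, with $\ell\ge0$ and $|m|\le\ell$. We call $(\ell,m)$ a \emph{mode} and always write
\[
\la=\ell+\tfrac12 .
\]
Finally, $X=\{b\le x\le\rho\}\times\Sp$, where $\rho$ is any sufficiently large number.

\subsection{The wave operator and its resolvent}

We use ingoing Kerr coordinates $(t,r,\theta,\varphi)$, so $t$ is the advanced time. In these coordinates $(r^2+a^2\cos^2\theta)\Box=P(\pd_t)$, where
\begin{equation}\label{eq.P}
P(\ze)=\pd_r\Delta\pd_r+\Delta_{\Sp}+2a\,\pd_r\pd_\varphi
+2\ze\big((r^2+a^2)\pd_r+r+a\,\pd_\varphi\big)+a^2\ze^2\sin^2\theta .
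\end{equation}
Let $F$ be smooth and compactly supported in $\R\times\{b\le x<\rho\}\times\Sp$, and let $\psi$ be the retarded solution of $P(\pd_t)\psi=F$. The Cauchy problem with smooth, compactly supported data reduces to this one by a cutoff in time. The Laplace transform $\widehat F(\ze)=\int_\R e^{-\ze t}F\,dt$ is entire, and it decreases rapidly in vertical strips.

The following facts are known.

\begin{theo}[\cite{Whiting,SR,Hintz} for (i) and (iii); \cite{Stucker} for (ii)]\label{th.known}
Let $f$ range over the smooth functions supported in $b\le x<\rho$.
\begin{enumerate}[(i)]
\item For $\Re\ze>0$ the equation $P(\ze)u=f$ has an outgoing solution $u=R(\ze)f$. It is smooth on $x\ge b$, and $e^{\ze r_*}u$ is bounded as $r\to\infty$. For every $c>0$,
\begin{equation}\label{eq.brom}
\psi(t)=\frac1{2\pi i}\int_{\Re\ze=c}e^{\ze t}R(\ze)\widehat F(\ze)\,d\ze .
\end{equation}
\item For every $p$ there are $p'$, $\gamma_0>0$ and $C>0$ such that the cut-off resolvent $f\mapsto R(\ze)f|_X$ extends to $\{\Re\ze>-\gamma_0\}\setminus(-\infty,0]$ as a meromorphic family of operators from $H^{p'}$ to $H^p(X)$. For $|\Re\ze|<\gamma_0$ and $|\Im\ze|\ge C$ it has no poles, and its norm is at most $C|\ze|^C$.
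\item There are no poles with $\Re\ze\ge0$, $\ze\ne0$.
\end{enumerate}
\end{theo}

The references use other time and azimuthal coordinates. On $X$ these differ from ours by smooth functions of $r$, which affects only the constants in (ii). Parts (ii) and (iii) will not be needed until Section~\ref{s.time}.

\subsection{Function spaces}

The norm of $H^s(\Sp)$ is $(\sum\la^{2s}|h_{\ell m}|^2)^{1/2}$. For an integer $p\ge1$, let $\cH^p$ be the space of functions $f=\sum f_{\ell m}(x)e_{\ell m}$ on $X$ with
\[
\|f\|_{\cH^p}^2=\sum_{\ell,m}\sum_{j=0}^p\la^{4(p-j)}\|f_{\ell m}^{(j)}\|_{L^2(b,\rho)}^2<\infty .
\]
Then $H^{2p}(X)\subset\cH^p\subset H^p(X)$. Let $\cE^p$ be the space of those $u$ for which $\pd_ru$ and $\sum\la u_{\ell m}e_{\ell m}$ belong to $\cH^p$, with the natural norm.

By~\eqref{eq.P}, $P(\ze)-P(0)$ is a polynomial in $\ze$ whose coefficients are bounded operators from $\cE^p$ to $\cH^p$. The inequality $\la|u(\rho)|^2\le C(\la^2\|u\|_{L^2}^2+\|u'\|_{L^2}^2)$ shows that the trace at $x=\rho$ is bounded from $\cE^p$ to $H^{2p+1/2}(\Sp)$.

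\subsection{Separation of variables}

We need the spheroidal harmonics for complex frequencies, with estimates that are uniform in the mode.

\begin{lemma}\label{lem.sph}
For $|a\ze|^2<1/8$ there are holomorphic functions $B_{\ell m}(\ze)$, with $|B_{\ell m}|\le a^2$ and $B_{00}(0)=2a^2/3$, and operators $U(\ze)$ commuting with $\pd_\varphi$, with $U(0)=I$, such that
\[
(\Delta_{\Sp}+a^2\ze^2\sin^2\theta)\,Ue_{\ell m}=\big(-\ell(\ell+1)+\ze^2B_{\ell m}\big)Ue_{\ell m}.
\]
For each $s\in\R$, both $U-I$ and $U^{-1}-I$ are holomorphic near $\ze=0$ as operators from $H^s(\Sp)$ to $H^{s+1}(\Sp)$.
\end{lemma}

\begin{proof}
Fix $m$. On the circle with centre $-\ell(\ell+1)$ and radius $\la/2$, the resolvent of $\Delta_{\Sp}$ has norm at most $2/\la\le4$. So the Neumann series for the perturbed resolvent converges there, and the Riesz projection has rank one. Its eigenvalue lies within $|a\ze|^2$ of $-\ell(\ell+1)$, which defines $B_{\ell m}$. First-order perturbation theory gives $B_{00}(0)$ as the mean of $a^2\sin^2\theta$.

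Let $Ue_{\ell m}$ be the projection of $e_{\ell m}$. The Neumann series gives $U=I+\sum_{j\ge1}(a\ze)^{2j}U_j$, with $\|U_je_{\ell m}\|_{L^2}\le(2/\la)^j\le4^j/\la$. Multiplication by $\sin^2\theta$ changes $\ell$ by at most $2$, so $U_j$ changes it by at most $2j$. Hence the norm of $U_j$ from $H^s$ to $H^{s+1}$ is at most $(4j+1)^{|s|+2}4^j$, and the series converges. Finally, $U$ is invertible on $H^s$ for small $\ze$, and $U^{-1}-I=-(U-I)U^{-1}$.
\end{proof}

If $P(\ze)u=0$ in a range of $r$, each coefficient $\mathsf u=(U^{-1}u)_{\ell m}$ satisfies there the \emph{radial equation}
\begin{equation}\label{eq.rad}
(\Delta\mathsf u')'+2H\mathsf u'+\big(H'+2iam\ze-\ell(\ell+1)+\ze^2B_{\ell m}\big)\mathsf u=0,
\qquad H=(r^2+a^2)\ze+iam .
\end{equation}
With $D=x\pd_x$, the substitution
\begin{equation}\label{eq.sub}
\mathsf u=\exp\Big(-\int_\rho^x\frac H\Delta\,dx\Big)\Big(\frac x\Delta\Big)^{1/2}y
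\end{equation}
transforms it into
\begin{equation}\label{eq.y}
D^2y=(\la^2+Q)y,\qquad Q=Q_0+\ze Q_1+\ze^2Q_2,
\end{equation}
where
\[
Q_0=\frac{\ell(\ell+1)b^2}{\Delta}-\frac{(a^2m^2+b^2)x^2}{\Delta^2},\quad
Q_1=\frac{4iaMm\,rx^2}{\Delta^2},\quad
Q_2=\frac{x^2(r^2+a^2)^2}{\Delta^2}-\frac{x^2B_{\ell m}}{\Delta}.
\]
These functions are holomorphic for complex $|x|>b$, and $Q_0$ is even. For $|x|\ge2M$,
\begin{equation}\label{eq.Qb}
|Q_0|\le C\la^2|x|^{-2},\qquad |Q_1|\le C\la|x|^{-1},\qquad |Q_2-x^2-4Mx|\le C,
\end{equation}
with $C$ depending only on $M$.

For $\ze\ne0$, infinity is an irregular singular point of rank one. Regard $x$ and $\ze$ as points of the Riemann surface of the logarithm. By the classical theory~\cite[Ch.~7]{Olver}, there is a unique solution of~\eqref{eq.y} with
\[
y_{\rm out}(x,\ze)\sim x^{-1/2-2M\ze}e^{-\ze x},\qquad x\to\infty,\quad|\arg(\ze x)|<\pi/2 .
\]
It is holomorphic in $\ze$, and every solution independent of it grows exponentially in these directions. Since $Q$ is single-valued in both variables, uniqueness implies that
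\begin{equation}\label{eq.turn}
y_{\rm out}(x,e^{2\pi i}\ze)\ \text{ is a multiple of }\ y_{\rm out}(e^{2\pi i}x,\ze).
\end{equation}

\section{Monodromy of the radial equation}\label{s.mono}

By~\eqref{eq.turn}, the branching in the frequency is governed by the monodromy in the radius. In this section we estimate that monodromy and use its logarithm to remove the branching. Throughout, $|\ze|<\rho^{-2}$ and
\[
x_1=\rho\sqrt{2\la}\ge\rho .
\]

\subsection{Estimates on rays and circles}\label{ss.rays}

In this subsection the constants depend only on $M$. By~\eqref{eq.Qb}, for $\rho\le|x|\le e^3x_1$,
\begin{equation}\label{eq.small}
|Q-Q_0|\le C\la\rho^{-2},\qquad |Q_0|+|Q|\le C\la^2\rho^{-2},\qquad
|Q|\le C\la\rho^{-2}\ \text{ if }|x|\ge x_1 .
\end{equation}
The \emph{data} of a solution of~\eqref{eq.y} form the vector $Y=(Y_+,Y_-)^T$, where $Y_\pm=\la y\pm Dy$. Its \emph{slope} is $\om=Y_+/Y_-$. They satisfy
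\begin{equation}\label{eq.sys}
DY=\left[\la\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\frac Q{2\la}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right]Y,
\qquad D\om=2\la\om+\frac Q{2\la}(1+\om)^2 .
\end{equation}
On a ray we have $D=d/d\tau$, where $\tau=\log|x|$. If $|\om|\le1$ on an interval $[\tau,\tau']$, variation of constants gives
\begin{equation}\label{eq.ric}
|\om(\tau)|\le e^{-2\la(\tau'-\tau)}|\om(\tau')|+\la^{-2}\sup_{[\tau,\tau']}|Q| .
\end{equation}

\begin{lemma}\label{lem.ray}
If $\rho$ is large, the following hold for every mode.
\begin{enumerate}[(i)]
\item The propagator of~\eqref{eq.sys} from $x_1$ to $x_1e^{i\vartheta}$, $|\vartheta|\le2\pi$, is $\operatorname{diag}(e^{i\la\vartheta},e^{-i\la\vartheta})+O(\rho^{-2})$.
\item Let $\ze\neq0$. On the ray $\arg x=-\arg\ze$, $|x|\ge x_1$, the function $|x|^{\la/2}|y_{\rm out}|$ is largest at $|x|=x_1$, and at that point the slope of $y_{\rm out}$ has modulus at most $1/8$.
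\end{enumerate}
\end{lemma}

\begin{proof}
(i) Along the circle the diagonal term generates a unitary group. The other term is $O(\rho^{-2})$ by~\eqref{eq.small}, so Gronwall's inequality applies.

(ii) On the ray $\ze^2x^2=|\ze x|^2$, and~\eqref{eq.Qb} gives $\Re(\la^2+Q)\ge\la^2/2$. For $y=y_{\rm out}$ we get
\[
D^2|y|^2=2|Dy|^2+2\Re(\la^2+Q)|y|^2\ge\la^2|y|^2 .
\]
Since $y$ tends to $0$, comparison of $|y|^2$ with $e^{-\la\tau}$ proves the first claim. Moreover, $|y|^2$ is convex and tends to $0$, so $|Y_+|^2-|Y_-|^2=2\la D|y|^2\le0$. Thus $|\om|\le1$ on the ray. Applying~\eqref{eq.ric} with $\tau'-\tau=3$, we find $|\om|\le e^{-3}+C\rho^{-2}\le1/8$ at $|x|=x_1$.
\end{proof}

Define the matrix $\cM(\ze)$ by $Y(e^{2\pi i}x_1)=-\cM(\ze)Y(x_1)$. It is holomorphic, has determinant one, and satisfies $\|\cM-I\|\le C\rho^{-2}$, because $2\la$ is odd.

At $\ze=0$ there are Frobenius solutions $x^{\pm\la}\sum_{j\ge0}c_j^\pm x^{-2j}$. Indeed, $Q_0$ is even, and the divisors $(\pm\la-2j)^2-\la^2=4j(j\mp\la)$ do not vanish for $j\ge1$. Hence $\cM(0)=I$. We call the solution with exponent $-\la$ \emph{recessive}. The traceless matrix
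\[
\Theta(\ze)=\frac1{2\pi i}\log\cM(\ze)
\]
is holomorphic, and Schwarz's lemma gives $\|\Theta(\ze)\|\le C|\ze|$.

\begin{pro}\label{pro.v}
If $\rho$ is large, for every mode there is a holomorphic vector $v(\ze)=(\om_*(\ze),1)^T$ on the disc $|\ze|<\rho^{-2}$, with $|\om_*|\le1/4$, such that the data of $y_{\rm out}(\cdot,\ze)$ at $x_1$ are proportional to $e^{\Theta(\ze)\log\ze}v(\ze)$. The solution at $\ze=0$ with data $v(0)$ is recessive.
\end{pro}

\begin{proof}
Let $Y_{\rm out}(\ze)$ be the data at $x_1$. By~\eqref{eq.turn}, $Y_{\rm out}(e^{2\pi i}\ze)$ is proportional to $\cM Y_{\rm out}(\ze)$. So the line spanned by $e^{-\Theta\log\ze}Y_{\rm out}(\ze)$ is single-valued on the punctured disc.

For $|\arg\ze|\le\pi$, Lemma~\ref{lem.ray} bounds the slope of $Y_{\rm out}$ by $1/8+C\rho^{-2}$, and $\|\Theta\log\ze\|\le C\rho^{-2}\log\rho$. Therefore the slope $\om_*$ of the line is bounded by $1/4$, and its singularity at $0$ is removable.

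Let $\ze\downarrow0$, and normalize $y_{\rm out}$ to equal $1$ at $x_1$. Its data tend to a nonzero multiple of $v(0)$, and its modulus is at most $(x/x_1)^{-\la/2}$ for $x\ge x_1$. The limiting solution has the same bound, so it is recessive.
\end{proof}

\subsection{Behaviour at zero frequency}\label{ss.zero}

Here the mode is fixed, and the constants may depend on it.

\begin{lemma}\label{lem.high}
If $\ell\ge1$, there is a number $c=c_{\ell m}$ such that
\[
\Theta v=c\,\ze^2v+O(\ze^3),\qquad -\det\Theta=c^2\ze^4+O(\ze^5).
\]
\end{lemma}

\begin{proof}
The truncated equation $D^2y=(\la^2+Q_0+\ze Q_1)y$ has a regular singular point at infinity. It has a solution $y_0=x^{-\la}(1+\sum_{j\ge1}c_j(\ze)x^{-j})$, holomorphic in $\ze$. Let $E(\ze)$ be its data at $x_1$, and complete it to a basis $(E(\ze),E')$ with $E'$ constant. For a solution $y$ of~\eqref{eq.y}, the Wronskian $\mathcal W=y_0Dy-yDy_0$ is a constant multiple of the determinant of the two data vectors, and
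\begin{equation}\label{eq.wr}
D\mathcal W=\ze^2Q_2\,y_0\,y .
\end{equation}

First let $y$ have data $E(\ze)$ at $x_1$. Along the circle $|x|=x_1$ we have $y=y_0+O(\ze^2)$, and $y_0$ changes sign after one turn. Hence $\cM E=E+O(\ze^2)$. By~\eqref{eq.wr}, after one turn
\[
\mathcal W=\ze^2\oint Q_2y_0^2\,\frac{dx}x+O(\ze^4)=O(\ze^4),
\]
because $Q_2y_0^2$ is single-valued and is $O(|x|^{2-2\la})$, with $2\la\ge3$. So the $E'$-component of $\cM E$ is $O(\ze^4)$.

Since $\det\cM=1$, the other diagonal entry of $\cM$ is also $1+O(\ze^2)$. With $\mu^2=-\det\Theta$ we have $\cM=\cos(2\pi\mu)I+i\mu^{-1}\sin(2\pi\mu)\Theta$. It follows that, in our basis and for some $c$,
\begin{equation}\label{eq.Th}
\Theta=\begin{pmatrix}c\ze^2+O(\ze^3)&O(\ze)\\O(\ze^4)&-c\ze^2+O(\ze^3)\end{pmatrix}.
\end{equation}
This proves the formula for the determinant.

Now let $\ze>0$, and let $y$ be $y_{\rm out}$ normalized to equal $1$ at $x_1$. By Lemma~\ref{lem.ray}, $|Q_2y_0y|\le Cx^{2-3\la/2}\le Cx^{-1/4}$ for $x\ge x_1$. Integrating~\eqref{eq.wr} from $x_1$ to infinity, we get $\mathcal W(x_1)=O(\ze^2)$. So $Y_{\rm out}$ is proportional to $E+O(\ze^2)E'$.

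By~\eqref{eq.Th}, $v$ is then proportional to $E+\ep(\ze)E'$, with $\ep=O(\ze^2|\log\ze|)$ as $\ze\downarrow0$. The function $\ep$ is holomorphic at $0$, so $\ep=O(\ze^2)$. Applying~\eqref{eq.Th} to this vector finishes the proof.
\end{proof}

For the mode $\ell=0$ we have $x_1=\rho$. At zero frequency the radial equation has the solutions $1$ and
\[
q(x)=\int_x^\infty\frac{dx}\Delta=\frac1x+\frac{b^2}{3x^3}+O(x^{-5}),
\]
and $q$ is the recessive one. We describe the data of $y$ by the coordinates $(\alpha,\beta)$ defined by
\[
z:=(x/\Delta)^{1/2}y=\alpha+\beta q,\qquad \Delta z'=-\beta .
\]
This change of coordinates does not depend on $\ze$, and $v(0)$ is proportional to $(\alpha,\beta)=(0,1)$.

\begin{lemma}\label{lem.zero}
For $\ell=0$ we have $\Theta=\ze^2\Theta_2+O(\ze^3)$ where, in the coordinates $(\alpha,\beta)$,
\[
\Theta_2=\begin{pmatrix}\frac{22}3M^2&4M\\[2pt]-8M^3&-\frac{22}3M^2\end{pmatrix},
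\qquad \Theta_2^2=\Big(\frac{14}3M^2\Big)^2I .
\]
\end{lemma}

\begin{proof}
The equation for $z$ is $(\Delta z')'=\ze^2Gz$, where $G=(r^2+a^2)^2/\Delta-B_{00}(\ze)$. Equivalently,
\[
\alpha'=\ze^2Gq(\alpha+\beta q),\qquad \beta'=-\ze^2G(\alpha+\beta q).
\]
The factor $(x/\Delta)^{1/2}$ changes sign after one turn, so $\cM$ is the monodromy of this system. Write $[\,\cdot\,]$ for the coefficient of $x^{-1}$ in the Laurent expansion at infinity, taken at $\ze=0$. The first Picard iterate gives
\[
\Theta_2=\begin{pmatrix}[Gq]&[Gq^2]\\-[G]&-[Gq]\end{pmatrix}.
\]
Since $r^2+a^2=\Delta+2Mr$, at $\ze=0$ we have
\[
G=x^2+4Mx+\big(8M^2-b^2-\tfrac23a^2\big)+8M^3x^{-1}+O(x^{-2}).
\]
Thus $[G]=8M^3$, $[Gq^2]=4M$ and $[Gq]=8M^2-\frac23(a^2+b^2)=\frac{22}3M^2$.
\end{proof}

\subsection{Outgoing solutions as functions of two variables}\label{ss.two}

From now on $\rho$ is fixed. Constants may depend on it, but not on the mode.

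By Lemmas~\ref{lem.high} and~\ref{lem.zero}, the functions
\[
\nu^2=-\ze^{-4}\det\Theta,\qquad \widetilde v=\ze^{-2}\Theta v
\]
are holomorphic on the disc $|\ze|<\rho^{-2}$. Since $\Theta$ and $v$ are bounded uniformly in the mode, the maximum principle shows that $\nu^2$ and $\widetilde v$ are too. For $w\in\C$ we set
\[
V(\ze,w)=\cosh(\nu w)\,v+\frac{\sinh(\nu w)}{\nu}\,\widetilde v .
\]
This expression is even in $\nu$, hence holomorphic in $(\ze,w)$. For $\ze\ne0$ it equals $\exp(w\ze^{-2}\Theta)v$.

Let $\mathsf u_{\ell m}(x;\ze,w)$ be the solution of~\eqref{eq.rad} that corresponds, under~\eqref{eq.sub}, to the data $V(\ze,w)$ at $x_1$. By Proposition~\ref{pro.v},
\begin{equation}\label{eq.out}
\mathsf u_{\ell m}(\,\cdot\,;\ze,\ze^2\log\ze)\ \text{ corresponds to a nonzero multiple of }y_{\rm out}(\cdot,\ze).
\end{equation}
We put $\kappa=28M^2/3$. Exponentiating $\Theta_2$ shows that, up to a nonzero constant factor,
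\begin{equation}\label{eq.u00}
\mathsf u_{00}(x;0,w)=\frac{e^{-\kappa w/2}}7\Big(\frac3M(e^{\kappa w}-1)+(9-2e^{\kappa w})\,q(x)\Big).
\end{equation}
For $\ell\ge1$, let $Z_{\ell m}(\ze,w)$ be the logarithmic derivative of $\mathsf u_{\ell m}$ at $x=\rho$. For all $\ell\ge0$, let $Z^0_{\ell m}$ be that of the recessive solution $\mathsf u_{\ell m}(\,\cdot\,;0,0)$.

\begin{pro}\label{pro.Z}
We have $|Z^0_{\ell m}|\le C\la$. For every $W>0$ there is $\delta>0$ such that, for all modes with $\ell\ge1$, the function $Z_{\ell m}$ is holomorphic for $|\ze|<\delta$, $|w|<W$, and there
\[
|Z_{\ell m}(\ze,w)-Z^0_{\ell m}|\le C,\qquad Z_{\ell m}(0,w)=Z^0_{\ell m}.
\]
\end{pro}

\begin{proof}
The number $Z_{00}^0=q'(\rho)/q(\rho)$ is finite, so let $\ell\ge1$. By Lemma~\ref{lem.high}, $V(0,w)=e^{cw}v(0)$, and $c^2=\nu^2(0)$ is bounded uniformly in the mode. The vector $V$ is uniformly bounded for $|w|<W$, so $|V(\ze,w)-e^{cw}v(0)|\le C_W|\ze|$. Choose $\delta$ so that the slope of $V$ has modulus at most $1/2$.

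We follow the slope $\om$ of this solution along the real axis, from $x_1$ down to $\rho$. As long as $|\om|\le1$, \eqref{eq.small} and~\eqref{eq.ric} give $|\om|\le3/4$, since $\rho$ is large. Hence this bound holds on the whole interval. In particular $y(\rho)\ne0$, and~\eqref{eq.sub} gives
\[
Z_{\ell m}=\Big(-\frac{H+x}{\Delta}+\frac1{2x}+\frac\la x\,\frac{\om-1}{\om+1}\Big)\Big|_{x=\rho}.
\]
This function is holomorphic, is $O(\la)$, and does not depend on $w$ when $\ze=0$.

Let $\om^0$ be the slope for $\ze=0$. The difference $d=\om-\om^0$ satisfies
\[
Dd=\Big(2\la+\frac{Q_0}{2\la}(2+\om+\om^0)\Big)d+\frac{Q-Q_0}{2\la}(1+\om)^2 .
\]
By~\eqref{eq.small}, the coefficient of $d$ has real part at least $\la$, and the last term is bounded. Therefore
\[
|d(\rho)|\le(\rho/x_1)^\la+C/\la=(2\la)^{-\la/2}+C/\la\le C'/\la .
\]
Inserting this in the formula for $Z_{\ell m}$ gives the remaining estimate.
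\end{proof}

\section{Convergence of the low-frequency expansion}\label{s.conv}

The previous section allows us to replace the outgoing condition by a boundary condition at $x=\rho$ that is holomorphic in $(\ze,w)$. We first solve the resulting problem on $X$ at zero frequency, and then perturb.

\subsection{The stationary problem}

Let $\Lambda$ be the operator on $\Sp$ defined by $\Lambda e_{\ell m}=Z_{\ell m}^0e_{\ell m}$. It is bounded from $H^{s+1}$ to $H^s$. The coefficients of a function $u\in\cE^p$ belong to $H^2(b,\rho)$, so the pair
\[
\mathcal P_0u=\big(P(0)u,\ (\pd_ru-\Lambda u)|_{x=\rho}\big)
\]
is defined mode by mode. We put
\[
\mathcal Y^p=\cH^p\oplus H^{2p+1/2}(\Sp),\qquad
\mathcal X^p=\{u\in\cE^p:\mathcal P_0u\in\mathcal Y^p\},
\]
and give $\mathcal X^p$ the graph norm. The differentiation in the next proof is a stationary form of the red-shift commutation of M.~Dafermos and I.~Rodnianski~\cite{DR}.

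\begin{lemma}\label{lem.stat}
For every $p\ge1$, the operator $\mathcal P_0:\mathcal X^p\to\mathcal Y^p$ is an isomorphism.
\end{lemma}

\begin{proof}
For one mode the problem is
\begin{equation}\label{eq.stat}
(\Delta u')'+2iam\,u'-\ell(\ell+1)u=f\ \text{ on }(b,\rho),\qquad u'(\rho)-Z^0_{\ell m}u(\rho)=h .
\end{equation}
Norms without a subscript are $L^2$ norms.

Suppose first that $h=0$, and let $u\in H^2(b,\rho)$ be a solution. Extend $f$ by zero to $(b,\infty)$, and extend $u$ by the matching multiple of the recessive solution. The extension is $C^1$, with $u=O(x^{-\ell-1})$ and $u'=O(x^{-\ell-2})$. Multiply the equation by $2x\bar u'$ and take real parts. The term containing $am$ drops out, and integration by parts gives
\[
\int_b^\infty\big((x^2+b^2)|u'|^2+\ell(\ell+1)|u|^2\big)dx+b\,\ell(\ell+1)|u(b)|^2=2\Re\int_b^\rho x\bar u'f\,dx .
\]
Together with Hardy's inequality $\|u\|\le2\|xu'\|$ on $(b,\infty)$, this yields
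\begin{equation}\label{eq.base}
\|u'\|+\la\|u\|\le C\|f\| .
\end{equation}
In particular, the solution of~\eqref{eq.stat} is unique.

Let $f$ be a polynomial. The point $x=b$ is regular singular, and the divisors in the recursion for a power series solution are $2j(bj+iam)\ne0$, $j\ge1$. So there is a solution analytic on $[b,\rho]$ for each value of $u(b)$. By uniqueness, exactly one of these solutions satisfies the boundary condition. Differentiating the equation $j\ge1$ times, we get
\[
\Delta u^{(j+2)}+\big(2(j+1)x+2iam\big)u^{(j+1)}=f^{(j)}+\big(\ell(\ell+1)-j(j+1)\big)u^{(j)} .
\]
Multiply by $2\bar u^{(j+1)}$, take real parts and integrate over $(b,\rho)$. The left side becomes
\[
(\rho^2-b^2)|u^{(j+1)}(\rho)|^2+(4j+2)\int_b^\rho x|u^{(j+1)}|^2dx .
\]
Since $b>0$, it follows that $\|u^{(j+1)}\|\le C_j(\|f^{(j)}\|+\la^2\|u^{(j)}\|)$. Starting from~\eqref{eq.base}, induction on $j$ gives
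\[
\|u\,e_{\ell m}\|_{\cE^p}\le C_p\|f\,e_{\ell m}\|_{\cH^p}.
\]
By density, existence and this estimate extend to all $f\in H^p(b,\rho)$.

If $h\ne0$, subtract $u_1=h\,(x-\rho)e^{\la(x-\rho)}$, for which $u_1(\rho)=0$ and $u_1'(\rho)=h$. We have $\|u_1^{(j)}\|\le C_j\la^{j-3/2}|h|$. Hence the $\cE^p$ norm of $u_1e_{\ell m}$ and the $\cH^p$ norm of $P(0)(u_1e_{\ell m})$ are at most $C_p\la^{2p+1/2}|h|$. All constants are independent of the mode, so the solutions can be summed.
\end{proof}

\subsection{The resolvent as a function of two variables}

Recall that $\kappa=28M^2/3$. We define
\[
g(w)=\frac3M\,\frac{e^{\kappa w}-1}{9-2e^{\kappa w}},\qquad
w_0=\frac{\log(9/2)}\kappa,\qquad
J(f)=\frac1{4\pi}\int_Xf\,dr\,dS .
\]
The set of poles of $g$ is $\Sigma=w_0+2\pi i\kappa^{-1}\mathbb Z$.

\begin{theo}\label{th.conv}
Let $|a|<M$, let $\rho$ be large and let $p\ge1$. There are an open set $\Omega\subset\C^2$ containing $\{0\}\times(\C\setminus\Sigma)$, and a holomorphic function $\cR$ on $\Omega$ with values in the bounded operators from $\cH^p$ to $\cE^p$, with the following properties.
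\begin{enumerate}[(i)]
\item For all sufficiently small $\ze$ with $\Re\ze>0$, and all smooth $f$ supported in $x<\rho$,
\[
R(\ze)f|_X=\cR(\ze,\ze^2\log\ze)f .
\]
\item For $w\notin\Sigma$, the function $\cR(0,w)f-\cR(0,0)f$ is constant on $X$ and equals $-g(w)J(f)$.
\end{enumerate}
\end{theo}

\begin{proof}
For $u\in\mathcal X^p$, we define $\Gamma(\ze,w)u$ through its coefficients, with all functions evaluated at $x=\rho$:
\begin{align*}
(\Gamma u)_{\ell m}&=(U^{-1}\pd_ru)_{\ell m}-Z_{\ell m}\,(U^{-1}u)_{\ell m},\qquad \ell\ge1,\\
(\Gamma u)_{00}&=\mathsf u_{00}\,(U^{-1}\pd_ru)_{00}-\mathsf u_{00}'\,(U^{-1}u)_{00}.
\end{align*}
Let $Z$ be the diagonal operator with entries $Z_{\ell m}$ for $\ell\ge1$, and $Z^0_{00}$ for $\ell=0$. Then
\[
U^{-1}\pd_ru-ZU^{-1}u=U^{-1}(\pd_ru-\Lambda u)+[U^{-1}-I,\Lambda]u-(Z-\Lambda)U^{-1}u .
\]
The traces of $u$ and $\pd_ru-\Lambda u$ belong to $H^{2p+1/2}(\Sp)$. By Lemma~\ref{lem.sph} and Proposition~\ref{pro.Z}, the three operators on the right are bounded on this space, and they are holomorphic near $\{0\}\times\C$. The coefficient $(\Gamma u)_{00}$ is a holomorphic family of bounded functionals. Therefore
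\[
\mathcal P(\ze,w)=\big(P(\ze),\Gamma(\ze,w)\big):\mathcal X^p\to\mathcal Y^p
\]
is holomorphic in a neighbourhood of $\{0\}\times\C$.

At $\ze=0$ this operator agrees with $\mathcal P_0$, except for the boundary condition of the mode $\ell=0$. If $P(0)u=f$, the spherical means satisfy $(\Delta u_{\rm av}')'=f_{\rm av}$. So $u_{\rm av}$ is determined up to an additive constant, and $\Delta u'_{\rm av}=J(f)$ at $x=\rho$. The boundary condition determines the constant precisely when $\mathsf u_{00}'(\rho;0,w)\ne0$. By~\eqref{eq.u00}, this means $w\notin\Sigma$. For these $w$, Lemma~\ref{lem.stat} shows that $\mathcal P(0,w)$ is an isomorphism.

Let $\Omega$ be the open set on which $\mathcal P$ is invertible, and put $\cR(\ze,w)f=\mathcal P(\ze,w)^{-1}(f,0)$. For $u=\cR(0,w)f$, formula~\eqref{eq.u00} and the identity $\Delta q'=-1$ give
\[
u_{\rm av}(\rho)=-J(f)\big(q(\rho)+g(w)\big).
\]
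The other modes do not depend on $w$, which proves (ii).

Finally, let $u=R(\ze)f$, with $\ze$ small and $\Re\ze>0$. For $x\ge\rho$, each coefficient $(U^{-1}u)_{\ell m}$ solves~\eqref{eq.rad}. By Theorem~\ref{th.known}(i), the corresponding $y$ grows at most polynomially, so it is a multiple of $y_{\rm out}$. By~\eqref{eq.out}, $\Gamma(\ze,\ze^2\log\ze)u=0$. The smooth function $u|_X$ belongs to $\mathcal X^p$, and $(\ze,\ze^2\log\ze)\in\Omega$. This proves (i).
\end{proof}

\begin{rema}
For every $W<w_0$ there is $\delta>0$ such that the Taylor series of $\cR$ converges in operator norm for $|\ze|\le\delta$, $|w|\le W$. Hence the cut-off resolvent continues holomorphically to the part of the Riemann surface of the logarithm where $|\ze|<\delta$ and $|\ze^2\log\ze|<W$. At distance $|\ze|$ from the origin, this region contains a number of sheets of order $|\ze|^{-2}$.
\end{rema}

\section{The late-time expansion}\label{s.time}

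We return to the wave $\psi$ with source $F$. Fix $p\ge0$, and let $\|\cdot\|$ be the norm of $C^p(X)$. Constants may now depend on $F$ and $p$. We first construct the expansion and estimate its remainders, and then determine the size of its terms.

\subsection{The formal series and its Borel transform}

Apply Theorem~\ref{th.conv} with $p+2$ in place of $p$, and use the Sobolev embedding. For every $W<w_0$ there are $C,\delta>0$ such that
\begin{equation}\label{eq.Phi}
\cR(\ze,w)\widehat F(\ze)=\sum_{j,k\ge0}\Phi_{jk}\ze^jw^k,\qquad \|\Phi_{jk}\|\le C\delta^{-j}W^{-k}.
\end{equation}
So, near the origin, $\widehat\psi(\ze):=R(\ze)\widehat F(\ze)|_X$ equals $\sum_{n\ge0}\ze^n\Pi_n(\log\ze)$, where
\[
\Pi_n(L)=\sum_{k\le n/2}\Phi_{n-2k,k}L^k .
\]
For small $\xi>0$, its jump across the negative axis is given by a convergent series:
\begin{equation}\label{eq.B}
\cB(\xi):=\frac{\widehat\psi(\xi e^{-i\pi})-\widehat\psi(\xi e^{i\pi})}{2\pi i}=\sum_{n\ge3}\xi^{n-1}\cB_n(\log\xi),
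\end{equation}
with
\[
\cB_n(L)=\frac{(-1)^{n-1}}{2\pi i}\big(\Pi_{n-1}(L-i\pi)-\Pi_{n-1}(L+i\pi)\big).
\]
The polynomial $\cB_n$ has degree at most $(n-3)/2$. From~\eqref{eq.Phi} we get two estimates, valid for all $L\in\C$:
\begin{equation}\label{eq.Bn}
\|\cB_n(L)\|\le C_0^n(1+|L|)^{(n-3)/2},\qquad
\|\cB_n(L)\|\le C_W\,n\,W^{-n/2}(K+|L|)^{n/2}.
\end{equation}
The second one holds for every $W<w_0$ and every $K\ge\pi+W\delta^{-2}$.

The Laplace transform of the $n$th term of~\eqref{eq.B} is $t^{-n}T_n(\log t)$, where
\begin{equation}\label{eq.T}
T_n(L)=\int_0^\infty e^{-s}s^{n-1}\cB_n(\log s-L)\,ds .
\end{equation}
This is a polynomial of degree at most $(n-3)/2$ with coefficients in $C^p(X)$. Thus $\cB$ is the Borel transform of the formal series $\sum_{n\ge3}t^{-n}T_n(\log t)$.

\begin{lemma}\label{lem.mom}
There is an absolute constant $C$ such that, for $n\ge1$, $K\ge1$, $0\le d\le n/2$ and $L\in\C$,
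\[
\int_0^\infty e^{-s}s^{n-1}(K+|\log s-L|)^d\,ds\le Ce^{n/K}\,n!\,(K+|\log n-L|)^d .
\]
\end{lemma}

\begin{proof}
We have $K+|\log s-L|\le(K+|\log n-L|)e^{|\log(s/n)|/K}$. With $\ep=1/(2K)$, the $d$th power of the last factor is at most $(s/n)^{\ep n}+(s/n)^{-\ep n}$. It remains to bound $n^{-\eta n}\Gamma(n+\eta n)$ for $\eta=\pm\ep$, where $\Gamma$ is now Euler's function. By Stirling's formula, this quantity is at most
\[
Cn^ne^{-n}\exp\big(n[(1+\eta)\log(1+\eta)-\eta]\big)\le C\,n!\,e^{n\eta^2}. \qedhere
\]
\end{proof}

\subsection{Remainder estimates and summation to the least term}

The next proof adapts to logarithmic series the classical use of the incomplete Laplace transform in Gevrey asymptotics (see~\cite{Balser}).

\begin{theo}\label{th.exp}
There are $\gamma,C>0$ such that, for all $t>0$,
\begin{equation}\label{eq.inc}
\Big\|\psi(t)-\int_0^\gamma e^{-\xi t}\cB(\xi)\,d\xi\Big\|\le Ce^{-\gamma t},
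\end{equation}
and, for all $N\ge3$,
\begin{equation}\label{eq.rem}
\Big\|\psi(t)-\sum_{n=3}^{N-1}t^{-n}T_n(\log t)\Big\|\le C^NN!\,t^{-N}\big(1+|\log(t/N)|\big)^{(N-3)/2}.
\end{equation}
\end{theo}

\begin{proof}
By Theorem~\ref{th.conv}, $\widehat\psi$ is holomorphic and bounded in a small disc slit along the negative axis. By Theorem~\ref{th.known}(ii), it is holomorphic and rapidly decreasing in a vertical strip when $|\Im\ze|$ is large. The remaining part of the imaginary axis is compact, and it contains no pole by Theorem~\ref{th.known}(iii).

So, for small $\gamma$, we may move the contour in~\eqref{eq.brom} to the line $\Re\ze=-\gamma$ together with the two sides of $[-\gamma,0]$. The line contributes $O(e^{-\gamma t})$, and the two sides give the integral in~\eqref{eq.inc}.

The function $\chi(\xi)=\xi(1+|\log\xi|)^{1/2}$ is increasing on $(0,\infty)$ and tends to $0$ at the origin. Take $\gamma$ so small that $C_0\chi(\gamma)\le1/2$. By~\eqref{eq.Bn}, the $n$th term of~\eqref{eq.B} has norm at most $C_0^n\xi^2\chi(\xi)^{n-3}$.

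For $\xi\le\gamma$ we sum these bounds over $n\ge N$. For $\xi>\gamma$ we sum them over $n<N$, using $\chi(\xi)^{n-N}\le\chi(\gamma)^{n-N}$. In both cases,
\[
\Big\|\mathbf 1_{(0,\gamma]}(\xi)\cB(\xi)-\sum_{n=3}^{N-1}\xi^{n-1}\cB_n(\log\xi)\Big\|\le C_1^N\xi^{N-1}(1+|\log\xi|)^{(N-3)/2}.
\]
Integrate against $e^{-\xi t}$, and apply Lemma~\ref{lem.mom} with $K=1$ and $L=\log t$. Since $e^{-\gamma t}\le N!(\gamma t)^{-N}$, estimate~\eqref{eq.rem} follows from~\eqref{eq.inc}.
\end{proof}

Asymptotic expansions are unique, so the coefficients of $T_n$ do not depend on $p$ or $\rho$. In particular they are smooth on $x\ge b$.

\begin{cor}\label{cor.least}
For every sufficiently small $\ep>0$ and all $t\ge3/\ep$,
\[
\Big\|\psi(t)-\sum_{3\le n<\ep t}t^{-n}T_n(\log t)\Big\|\le e^{-\ep t}.
\]
\end{cor}

\begin{proof}
Take $N=\lceil\ep t\rceil$ in~\eqref{eq.rem}. Since $N!\le N^N$ and $N/t\le2\ep$, the right side is at most $(C\chi(2\ep))^N$. This is at most $e^{-N}$ if $\ep$ is small.
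\end{proof}

\subsection{Leading logarithms and divergence}

We put
\[
J_F=J\big(\widehat F(0)\big)=\frac1{4\pi}\int F\,dt\,dr\,dS .
\]
This number determines the highest logarithm of every odd order.

\begin{pro}\label{pro.top}
For $k\ge0$, the coefficient of $t^{-2k-3}(\log t)^k$ in the expansion of $\psi$ is constant in space and equals
\[
a_k=(-1)^k\,\frac{98M}9\,J_F\,\frac{(2k+2)!}{k!}\Big(\frac{28M^2}3\Big)^k\sum_{j\ge1}j^{k+1}\Big(\frac29\Big)^j .
\]
If $J_F\ne0$, then $|a_k|=(2k+3)!\,w_0^{-k}e^{o(k)}$ as $k\to\infty$.
\end{pro}

\begin{proof}
By Theorem~\ref{th.conv}(ii), $\Phi_{0,k+1}=-J_Fg^{(k+1)}(0)/(k+1)!$. The coefficient of $L^k$ in $\cB_{2k+3}$ is $-(k+1)\Phi_{0,k+1}$. Hence~\eqref{eq.T} gives
\[
a_k=(-1)^k(2k+2)!\,J_F\,\frac{g^{(k+1)}(0)}{k!}.
\]
The stated formula follows from
\[
g'(w)=\frac{196M\,e^{\kappa w}}{(9-2e^{\kappa w})^2}=\frac{98M}9\sum_{j\ge1}j\Big(\frac29\Big)^je^{j\kappa w}.
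\]
The only singularity of $g'$ of least modulus is the double pole $w_0$. So its $k$th Taylor coefficient is asymptotic to a nonzero multiple of $kw_0^{-k}$.
\end{proof}

\begin{rema}
The first two values are $a_0=T_3=8MJ_F$ and $a_1=-1408M^3J_F$. The value of $a_0$ agrees with the constant in Price's law found in~\cite{Hintz}, where the wave operator has the opposite sign.
\end{rema}

If $J_F\ne0$, the terms $a_kt^{-2k-3}(\log t)^k$ are unbounded for every $t>1$, so the double series in $1/t$ and $\log t$ diverges. Our last result shows that grouping the terms by powers of $t$ does not help, and gives their exact size.

\begin{theo}\label{th.div}
Suppose that $J_F\ne0$, and evaluate the polynomials $T_n$ at a fixed point of $X$. Then, for almost every $t>0$,
\[
\limsup_{n\to\infty}\left(\frac{|t^{-n}T_n(\log t)|}{n!\,(\log n)^{n/2}}\right)^{1/n}=\frac1{t\sqrt{w_0}}=\frac Mt\sqrt{\frac{28}{3\log(9/2)}} .
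\]
In particular, the series $\sum_nt^{-n}T_n(\log t)$ diverges for almost every $t>0$.
\end{theo}

\begin{proof}
The second estimate in~\eqref{eq.Bn} and Lemma~\ref{lem.mom} give
\begin{equation}\label{eq.up}
|T_n(L)|\le C_W\,n\,e^{n/K}\,n!\,W^{-n/2}(K+|L-\log n|)^{n/2},\qquad L\in\C .
\end{equation}
Here $W<w_0$ is arbitrary and $K$ is arbitrarily large. This proves the upper bound for every $t$.

For the lower bound let $n=2k+3$. Put $\sigma=\sqrt{\log n}$ and factor
\[
T_n(L)=a_k\prod_{j=1}^k(L-\log n-L_j).
\]
By~\eqref{eq.up}, on the circle $|L-\log n|=\sigma$ we have $|T_n|\le n!\,w_0^{-k}\sigma^ke^{o(n)}$. Jensen's formula and Proposition~\ref{pro.top} then yield
\[
\prod_{j=1}^k\max(1,|L_j|/\sigma)\le e^{o(n)} .
\]
Let $k'$ be the number of indices with $|L_j|>\sigma^{3/2}$. Then $\sigma^{k'/2}\le e^{o(n)}$, that is, $(\log n)^{k'}=e^{o(n)}$.

Let $L$ vary in a bounded real interval. Each of the other $k-k'$ factors has modulus $(1+o(1))\log n$, uniformly. The $k'$ exceptional factors form a monic polynomial. By P\'olya's inequality, the set of real points where a monic polynomial of degree $k'$ has modulus less than $\eta^{k'}$ has measure at most $4\eta$ (see~\cite[Sections~5.2 and~5.3]{Ransford}). Take $\eta=1/\log n$. Outside a set $S_k$ of measure at most $4/\log n$, we obtain
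\[
|T_n(L)|\ge|a_k|\,(\log n)^{k-2k'}e^{o(n)}=n!\,\Big(\frac{\log n}{w_0}\Big)^{n/2}e^{o(n)} .
\]
The measures of the sets $S_k$ tend to zero. Hence almost every $L$ lies outside infinitely many of them, and the lower bound follows on taking $L=\log t$.
\end{proof}

\end{document}
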